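\documentclass{amsart}
\usepackage{geometry,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\la{\lambda}
\newcommand\al{\alpha}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\Ind{\mathrm{Ind}}
\newcommand\sig{\mathrm{sig}}
\newcommand\Z{\mathbb{Z}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fp{\mathfrak{p}}
\newcommand\hf{\tfrac12}

\begin{document}
\title{The genuine unitary dual of complex simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all irreducible unitary representations of the simply connected complex group of type $E_6$, and those of type $E_7$ with nontrivial central character. Together with the known results on classical and spin groups, this determines the genuine unitary dual of every complex simple Lie group.
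\end{abstract}
\maketitle

\section{Introduction}
\subsection{The unitary dual}
Let $G$ be a simply connected complex simple Lie group, regarded as a real group. Call an irreducible representation \emph{genuine} if the centre of $G$ acts nontrivially. The unitary dual $\widehat G$ was determined by Duflo \cite{D79} in rank two, by Vogan \cite{V86} in type $A$, and by Barbasch \cite{B89} for symplectic and orthogonal groups. Wong and Zhang \cite{WZ} completed types $B$ and $D$ by treating the representations of $Spin(m,\mathbb C)$ that do not descend to $SO(m,\mathbb C)$.

The groups $G_2$, $F_4$ and $E_8$ have trivial centre, so the genuine unitary dual remains to be found for $E_6$ and $E_7$. We settle both. Since $E_7$ has a Levi subgroup of type $E_6$, this requires the whole unitary dual of $E_6$.

\subsection{Unipotent representations and earlier work}
One expects $\widehat G$ to be generated from unipotent representations by unitary induction and complementary series. Special unipotent representations were introduced in \cite{BV85}, and genuine ones for even spin groups were constructed by Brega \cite{Br99}; see \cite{TWZ} for their role in a Shimura correspondence. A general definition is given in \cite{LMM}. Davis and Mason-Brown \cite{DM} proved that all these representations are unitary.

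For complex $E_6$ and $E_7$, the unitary representations with Dirac cohomology were classified in \cite{Do,DW1}, and \cite{DW2} gives a general bound on $\widehat G$. The algorithm of \cite{ALTV}, implemented in \texttt{atlas}, decides unitarity by machine. The Iwahori-spherical unitary dual of $p$-adic $E_6$ is found in \cite{C06}. We know of no published classification for complex $E_6$ or $E_7$.

\subsection{Main results}
\begin{theorem}[Theorems \ref{thm-e6} and \ref{thm-e7}]\label{thm-intro}
Let $\pi$ be an irreducible $(\fg,K)$-module of complex $E_6$, or a genuine one of complex $E_7$. Then $\pi$ is unitary if and only if it is the lowest $K$-type summand of a module unitarily induced from a proper Levi subgroup, or it is one of the following.
\begin{itemize}
\item For $E_6$: the trivial or the minimal representation; a member of one of three explicit spherical complementary series; or one of three nonspherical representations with infinitesimal character $\rho/3$.
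\item For $E_7$: the genuine unipotent representation with infinitesimal character $\rho/2$; or a member of an explicit complementary series induced from a Brega representation of $Spin(12,\mathbb C)$.
\end{itemize}
\end{theorem}

The proper Levi subgroups have simple factors of types $A$, $D$ and $E_6$. Hence Theorem \ref{thm-intro} and \cite{V86,B89,WZ} determine the genuine unitary dual of \emph{every} complex simple Lie group. The description may contain repetitions. We do not treat $F_4$, $E_8$, or the non-genuine representations of $E_7$.

The proof uses no computer calculation. A symmetry of the extended Dynkin diagram leaves only a few possible integral root systems. These are handled by an inequality, in the spirit of Parthasarathy's Dirac inequality, obtained by tensoring with a minuscule representation.

\subsection{Structure of the manuscript}
Section \ref{sec-prelim} collects known tools. Section \ref{sec-main} states the result for $E_6$, and Section \ref{sec-unitary} proves that the listed modules are unitary. The inequality is developed in Section \ref{sec-test} and applied to $E_6$ in Section \ref{sec-nonunit}. Section \ref{sec-e7} treats $E_7$.

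\section{Preliminaries}\label{sec-prelim}
\subsection{Representations for complex groups}
All root systems are simply laced, with $\|\al\|^2=2$ and Bourbaki numbering. Levi subgroups contain a fixed Cartan subgroup. Write $V_\delta$ for the $K$-type with extremal weight $\delta$. Let $X(\la_L;\la_R)$ be the principal series, and put
$$\mu=\la_L-\la_R,\qquad \nu=\la_L+\la_R,\qquad \la=\nu/2.$$
Let $J=J(\la_L;\la_R)$ be the irreducible subquotient containing the lowest $K$-type $V_\mu$. Write $J_M$ for the module of a Levi subgroup $M$ with the same parameter. The centralizer of $\mu$ is always denoted $L$, so $J_L$ is a spherical module twisted by a unitary character.

\begin{definition}
$J$ is {\bf basic} if it is unitary and $J_M$ is not unitary for any proper Levi subgroup $M$.
\end{definition}

If $J_M$ is unitary, so is $J$. Thus it suffices to find a list of unitary modules containing all basic ones. If $J=\Ind_M^G(J_M)$ with $M$ proper and $J_M$ Hermitian, then $J$ is not basic. In particular we may assume that $\nu$ is real. Then $J$ is Hermitian exactly when some involution $w\in W$ satisfies $w\mu=\mu$ and $w\nu=-\nu$, that is, $\la_R=-w\la_L$ \cite[\S2]{B89}. Forms are normalized to be positive on $V_\mu$.

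\subsection{Hermitian forms}\label{sec-herm}
We use the following facts from \cite{V84}. In a continuous family of Hermitian modules $J$, the signature on a $K$-type is constant as long as its multiplicity is. All composition factors at the end of a complementary series are unitary.

Let $\sig$ be the difference of the positive and negative multiplicities, as a function of the $K$-type. Let $I(s)$ be an analytic (possibly constant) family of induced modules, with invariant Hermitian forms that are nondegenerate for $s$ slightly less than $s_0$. For such $s$,
\begin{equation}\label{eq-sig}
\sig\, I(s)=\sum_\pi c_\pi\,\sig\,\pi .
\end{equation}
Here $\pi$ runs over the Hermitian composition factors of $I(s_0)$, and $c_\pi=\pm1$ if $\pi$ has multiplicity one.

Put $\rho_n=(\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2)$. Stein's series of $GL(2a,\mathbb C)$ has $\mu=0$ and $\la=(\rho_a+t,\rho_a-t)$, and is unitary for $0\le t<\hf$. Its $K$-types $(k_1,\dots,k_a,-k_a,\dots,-k_1)$ have multiplicity one. On $\gamma_j=(1^j,0,\dots,0,(-1)^j)$ the operator defining the form is the scalar
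\begin{equation}\label{eq-stein}
\prod_{i=0}^{j-1}\frac{a-i-2t}{a-i+2t};
\end{equation}
see \cite[\S12]{V86} and \cite{B10}.

\subsection{Intertwining operators}
For a root $\al$ put $p_\al=\ip{\la_L}\al$ and $q_\al=\ip{\la_R}\al$. Let $R=\{\al: p_\al\in\Z\}$ be the integral root system. Call $\al\in R$ {\bf active} if $p_\al q_\al>0$. The lowest $K$-type of $X_\al:=X(\la_L;s_\al\la_R)$ has extremal weight $\mu+q_\al\al$, of squared length $\|\mu\|^2+2p_\al q_\al$.

The next lemma is a standard use of the factorization of intertwining operators; compare \cite{B89,WZ}.

\begin{lemma}\label{lem-transfer}
Each composition factor of $\Ind_M^G(J_M)$ other than $J$ occurs in $X_\al$ for some active root $\al$ outside $M$.

Suppose $V_\delta$ occurs in none of these $X_\al$, for instance because $\|\delta\|^2<\|\mu\|^2+2p_\al q_\al$ for all of them. If $J$ is unitary and $J_M$ is Hermitian, then the form of $J_M$ is positive on the $K\cap M$-type with extremal weight $\delta$.
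\end{lemma}
\begin{proof}
Choose a parabolic subgroup $MN$ and a chamber $C$ for which $\nu$ is dominant. Pass from $C$ to $-C$ in three steps: make the roots of $N$ positive, reverse the roots of $M$, and reverse the remaining roots. The long intertwining operator, whose image is $J$, factors accordingly as $A_3A_2A_1$. The image of $A_2$ is $\Ind_M^G(J_M)$. The operators $A_1$ and $A_3$ are products of rank one operators for roots $\al$ outside $M$. Such an operator is bijective unless $\al$ is active, and then its kernel and cokernel have the composition factors of $X_\al$ \cite{D75}. This proves the first claim.

Under the second hypothesis, the $V_\delta$-isotypic space of the induced module lies in the submodule generated by $V_\mu$, where the induced form is pulled back from $J$. Now apply Frobenius reciprocity.
\end{proof}

\subsection{Integral root systems of type $A$}\label{sec-typeA}
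Composition multiplicities depend only on $R$ and the restriction of the parameter to $R$ \cite{BG,S90}. So the composition factors of $\Ind_M^G(J_M)$ correspond bijectively to those of the analogous module for a group with root system $R$. We use this freely.

On a factor of $R$ of type $A$, the parameter is a multiset of \emph{points} $P_i=(\la_{L,i},\la_{R,i})$. Say that $P_j$ is \emph{above} $P_i$, written $P_j>P_i$, if both coordinates are strictly larger. Equivalently,
\begin{equation}\label{eq-above}
\la_j-\la_i\ge 1+\hf|\mu_j-\mu_i| .
\end{equation}
The root $e_i-e_j$ is active exactly when $P_i$ and $P_j$ are comparable. A \emph{string} is a set $\Sigma=\{P_1,\dots,P_k\}$ with $P_{i+1}=P_i-(1,1)$; it is the parameter of a character of $GL(k,\mathbb C)$. Write $\times$ for parabolic induction. If $Q>P_1$, the degenerate series $J(\Sigma)\times J(Q)$ has two composition factors. One is finite-dimensional, and the other is obtained by exchanging the second coordinates of $Q$ and $P_1$. The case $Q<P_k$ is symmetric.

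\begin{lemma}\label{lem-split}
Let $\Sigma$ be a string and $\mathfrak n$ a multiset of points. Then $J(\Sigma)\times J(\mathfrak n)$ is irreducible if
\begin{itemize}
\item[(i)] no point of $\mathfrak n$ is above $P_1$ or below $P_k$; or
\item[(ii)] $\mathfrak n$ contains a copy $\Sigma'$ of $\Sigma$, the points of $\mathfrak n$ above $P_1$ form a chain for $<$, and so do those below $P_k$.
\end{itemize}
\end{lemma}
\begin{proof}
Twist by a high power of $\det/|\det|$. The exact functor of \cite{CW} then turns points into long segments, and preserves irreducible modules and induction. So the criterion of Lapid and M\'inguez \cite{LM} for a ladder representation applies. It asks for an injection
$$f:\{(i,Q):Q\in\mathfrak n,\ P_i<Q\}\longrightarrow\{(i,Q):Q\in\mathfrak n,\ P_i\le Q\text{ coordinatewise}\},$$
such that $f(i,Q)$ is $(i',Q)$ with $P_{i'}>P_i$ or $(i,Q')$ with $Q'<Q$. It also asks for such an injection with all inequalities reversed.

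In case (i) take $f(i,Q)=(i-1,Q)$. In case (ii) use the same formula, except on the chain formed by $\Sigma'$ and the points above $P_1$. There let $Q'$ be the next lower point of the chain. The second injection is symmetric.
\end{proof}

We also divide any multiset of real numbers into \emph{strings} $(x,x-1,\dots,y)$, by repeatedly removing a longest one. We call $x$ the upper end and $y$ the lower end. A string is \emph{centred} if $x=-y$.

\section{The main theorem}\label{sec-main}
\subsection{Reduction to a few integral root systems}
\begin{proposition}\label{prop-fold}
Let $J$ be basic, with $G$ of type $E_6$, or $G$ of type $E_7$ and $J$ genuine. After conjugation, $R$ has a basis $\Delta$ consisting of nodes of the extended Dynkin diagram. Moreover there is an involution $\theta\neq1$ of that diagram such that $\Delta$ contains all nodes moved by $\theta$, and $-w\in W(R)\theta$.
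\end{proposition}
\begin{proof}
The affine map $x(v)=\mu-wv$ fixes $\la_L$ and permutes the alcoves. Choose an alcove with $\la_L$ in its closure, and let $\Delta$ be the set of its walls through $\la_L$. Then $x=y\theta$, where $y$ is in the stabilizer of $\la_L$ in the affine Weyl group, and $\theta$ preserves the alcove and $\Delta$. For $E_6$ we have $-1\notin W$, so $\theta$ is one of the three reflections of the diagram. For $E_7$ we have $-1\in W$ and $\mu$ is not in the root lattice, so $\theta$ is the flip.

Suppose two nodes exchanged by $\theta$ are not in $\Delta$. The difference $\xi$ of the corresponding vertices of the alcove is orthogonal to $R$, and is negated by the linear part of $\theta$. So $w\xi=\xi$. The centralizer $M$ of $\xi$ therefore contains $R$ and $w$. By Lemma \ref{lem-transfer}, $J=\Ind_M^G(J_M)$ is not basic.
\end{proof}

\subsection{Coordinates for $E_6$}\label{sec-coord}
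Three cases remain for $E_6$.

\smallskip\noindent{\bf Case I: $2A_2\subseteq R\subseteq 3A_2$.} Write weights as $(u;u';z)$, with each triple projected to sum zero. The roots outside $3A_2$ are $\pm(e_a;e_b;e_i)$. The minuscule weights are $\pm(e_a;-e_b;0)$, $\pm(0;e_a;-e_i)$ and $\pm(-e_a;0;e_i)$. The map $\theta$ exchanges the first two factors. After conjugation,
$$\la_L=(u;u';z),\qquad \la_R=(u';u;z'),$$
where $z'=z$ or $z'$ is a reflection of $z$. Put $P_a=(u_a,u_a')$, $\mu_a=u_a-u'_a$ and $\nu_a=u_a+u'_a$.

\smallskip\noindent{\bf Case II: $R=A_5$ or $A_5+A_1$.} Write weights as $(v;s\beta)$, with $v\in\mathbb R^6$ taken modulo constants and $\beta$ a root orthogonal to $A_5$. The other roots are $e_i+e_j+e_k\pm\beta/2$, and the minuscule weights are $\pm(e_i+e_j)$ and $\pm e_i\pm\beta/2$. The element $w$ permutes the six coordinates. If $w\beta=\beta$, then $\beta$ is not active and $J$ is irreducibly induced from the centralizer of $\beta$. So $w\beta=-\beta$, and $\la=(\la_1,\dots,\la_6;s\beta)$, where we may take $s\ge0$. The level sets of $i\mapsto\mu_i$ are called \emph{rows}. The $\la_i$ in a row are congruent modulo $\Z$ and symmetric about $0$.

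\smallskip\noindent{\bf Case III: $R=E_6$.}

\smallskip
We say that $J$ {\bf splits} if Lemma \ref{lem-split} applies, with $\mathfrak n\ne\emptyset$, to a string of the $P_a$ (Case I) or to a centred string in a row (Case II). Such a $J$ is not basic. Indeed, let $\xi$ be the indicator vector of the string. Then $J$ is irreducibly induced from a Hermitian module of the centralizer of $(\xi;-\xi;0)$, respectively of $\xi$.

\subsection{Statement of the main theorem}
\begin{theorem}\label{thm-e6}
Let $G$ be of type $E_6$. The following modules are unitary, and every basic module is one of them.
\begin{itemize}
\item[(a)] $\mu=0$, and $\la=\rho$ or $\rho-\omega_4$.
\item[(b)] $\mu=0$, and $\la=(\rho_6;s\beta)$ with $0<s\le1$.
\item[(c)] $\mu=0$, and $\la=(\rho_3;\rho_3;(s+\hf,s-\hf,-2s))$ with $0<s\le\frac56$.
\item[(d)] $\mu=0$, and $\la=(\rho_3;\rho_3;z)$, where $k=z_1-z_2$ and $l=z_2-z_3$ satisfy $0\le l\le k$, and
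$$k+l<1,\qquad\text{or}\qquad k>1\ \text{ and }\ 2k+l<3 .$$
\item[(e)] $\mu=2\beta$, and $\la=((\rho_3+\frac23,\rho_3-\frac23);0)$ in the coordinates of Case II.
\item[(f)] $\mu=\omega_1$ or $\omega_6$, and $\la=(\frac73,\frac43,\frac13,1,0)$ in the standard coordinates of $L$, which has type $D_5$.
\end{itemize}
\end{theorem}

\section{Proof of unitarity}\label{sec-unitary}
In (b), (c) and (d), let $I$ be the module with the given parameter induced from a character of the Levi subgroup of type $A_5$, $2A_2+A_1$ and $2A_2$ respectively.

\begin{lemma}\label{lem-birat}
$I$ is irreducible at $s=\hf,\frac32$ in family (b), and at $s=\hf$ in family (c).
\end{lemma}
\begin{proof}
At these points $\la$ is integral. It is orthogonal to three positive roots in (b), and to seven in (c). So the Richardson orbit of its centralizer has dimension $66$, respectively $58$, and is $E_6(a_3)$, respectively $D_4(a_1)$. By \cite{BV85}, the maximal ideal with infinitesimal character $\la$ has associated variety $\overline{\mathcal O}$, where $\mathcal O$ is the dual orbit $A_2$, respectively $D_4(a_1)$. Hence the associated variety of each composition factor of $I$ contains $\mathcal O$.

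The orbit $\mathcal O$ is even, and $I$ is induced from its Jacobson--Morozov parabolic subgroup $P$. So $T^*(G/P)\to\overline{\mathcal O}$ is birational, and the associated cycle of $I$ is $\overline{\mathcal O}$ with multiplicity one \cite{BB}. There is thus only one composition factor.
\end{proof}

In (b), for $0\le s<1$ and $s\neq\hf$ there are no active roots outside $A_5$. In (c), for $0\le s<\frac56$ we have $R=2A_2+A_1$ unless $s\in\{0,\frac16,\hf\}$, and Lemma \ref{lem-split}(i) gives irreducibility at $0$ and $\frac16$. So in both families $I$ is irreducible on the half-open interval, and unitarily induced at $s=0$. This proves (b) and (c). The module (e) is the second composition factor of $I$ at the endpoint $s=\frac56$.

In (d) there are no active roots outside $2A_2$ when $l<k$. Both regions meet the line $l=0$. There $I$ is unitarily induced from Stein's series of $A_5$ with $2t=2k/3<1$. The points with $l=k$ are limits.

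In (f), $R=3A_2$ and the corresponding module for $R$ is finite-dimensional. Both $\la_L$ and $\la_R$ take the values $1,1,1,1,1,2$ on a basis of $R$, and so are conjugate to $\rho/3$. Hence both annihilators are the maximal ideal with infinitesimal character $\rho/3$. The maximal ideals at $\rho$, $\rho-\omega_4$ and $\rho/3$ are the unipotent ideals of the rigid orbits $0$, $A_1$ and $2A_2+A_1$ \cite[Table D.1]{LMM}. By \cite{DM}, an irreducible Harish-Chandra bimodule annihilated on both sides by a unipotent ideal is unitary. This proves (a) and (f).

\section{A non-unitarity criterion}\label{sec-test}
\subsection{The Casimir inequality}
Let $G$ be simple. Let $E$ be an irreducible holomorphic representation with highest weight $e$, and let $e^*$ be the highest weight of $E^*$.

\begin{lemma}\label{lem-cas}
Let $\delta$ be dominant. Suppose $J$ is Hermitian and its form is positive on the $K$-types in $V_\delta\otimes E^*$. If $V_\delta$ occurs in the summand of $E\otimes J$ with left infinitesimal character $\la'$, then
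$$\|\la'\|^2-\|\la_L\|^2\ge-\ip\delta{e^*}.$$
\end{lemma}
\begin{proof}
Give $E$ a $K$-invariant inner product. Then $\mathcal H=\mathrm{Hom}_K(V_\delta,E\otimes J)$ is a finite-dimensional Hilbert space. Let $C$ be the left Casimir operator of $E\otimes J$ minus that of $J$. Then $\|\la'\|^2-\|\la_L\|^2$ is an eigenvalue of $C$ on $\mathcal H$.

Let $(Y_a)$ be an orthonormal basis of $\mathrm{Lie}(K)$, and split $Y_a=Y_a^L+Y_a^R$ into holomorphic and antiholomorphic parts. On $J$ we have $(Y_a^L)^*=-Y_a^R$. Put $c(\delta)=\|\delta+\rho\|^2-\|\rho\|^2$. Then $C=c(e)-2\sum Y_a\otimes Y_a^L$, so
$$C+C^*=2c(e)-2\sum Y_a\otimes Y_a .$$
On the part of $\mathcal H$ coming from a $K$-type of $J$ with highest weight $\delta'$, this is the scalar $c(e)+c(\delta)-c(\delta')$. It is at least $-2\ip\delta{e^*}$, with equality only for $\delta'=\delta+e^*$.
\end{proof}

\begin{corollary}\label{cor-root}
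Let $J$ be spherical and unitary, and let $\eta$ be a root. Suppose $\ip{\la+\eta}\al>0$ for all $\al\in R$ with $\ip\la\al>0$. Then $\ip\la\eta\ge-2$.
\end{corollary}
\begin{proof}
Let $J'=J(\la+\eta;\la)$, whose lowest $K$-type is the adjoint representation $E$. By the translation principle \cite{BG}, the summand of $E\otimes J'$ with left infinitesimal character $\la$ is irreducible or zero. It contains the trivial $K$-type, so it is $J$. Hence $J'$ embeds in $E\otimes J$, and Lemma \ref{lem-cas} applies with $\delta=e$.
\end{proof}

\subsection{Free weights}
Let $\mu=0$ and let $E$ be minuscule. Let $G_0$ be the centralizer of $\la$, with Weyl group $W_0$, and let $\fg_1$ be the sum of the root spaces with $\ip\la\al=1$. For a weight $\eta$ of $E$, let $\fp_\eta$ be the parabolic subalgebra with roots $\ip\eta\al\ge0$.

\begin{definition}
$\eta$ is {\bf free} if a generic element of $\fg_1$ is $G_0$-conjugate into $\fp_\eta$.
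\end{definition}

We use two sources of free weights.
\begin{itemize}
\item Suppose $R$ has only factors of type $A$. Divide the coordinates of $\la$ in each factor into strings, and let $S$ be the set of roots $\al$ with $\ip\la\al=1$ joining neighbours in a string. The sum of their root vectors lies in the open $G_0$-orbit of $\fg_1$. So $\eta$ is free if $\ip\eta\al\ge0$ for all $\al\in S$.
\item Let $E$ be the standard representation in type $A$ or $D$, and let $n(x)$ be the multiplicity of $x$ as an eigenvalue of $\la$ on $E$. If $x>0$ and $n(-x)>n(1-x)$, every element of $\fg_1$ kills a vector of eigenvalue $-x$. So the weights with $\ip\la\eta=-x$ are free.
\end{itemize}

\begin{proposition}\label{prop-free}
Let $J$ be spherical and $\eta$ free. Then the $K$-type $E$ occurs in the summand of $E\otimes J$ with left infinitesimal character $\la+\eta$. If $J$ is Hermitian and positive on the $K$-types in $E\otimes E^*$, then
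$$\ip\la\eta>-\tfrac14\|e+e^*\|^2 .$$
\end{proposition}
\begin{proof}
Take $\delta=e$ above, and let $v_0\in\mathcal H$ come from the spherical vector. Let $z$ be in the centre of the left enveloping algebra, with Harish-Chandra polynomial $f$. The coefficient of $v_0$ in $zv_0$ is given by the partial trace of $z$ over $E$. Up to the factor $\dim E$, it is the value at $\la$ of the polynomial
\begin{equation}\label{eq-trace}
\sum_{\eta'\in We}f(\la+\eta')\prod_{\ip\al{\eta'}=1}\frac{\ip\la\al+1}{\ip\la\al}.
\end{equation}
This formula goes back to \cite{K75}. For finite-dimensional modules it follows from Weyl's dimension formula, and these are Zariski dense.

Suppose $\la+\eta'\in W(\la+\eta)$. The conjugating element lies in $W(R)$. As $E$ is minuscule, $W_0$ moves both weights into a fixed closed chamber of $R$ containing $\la$. Hence $\eta'\in W_0\eta$.

Let $F$ be the flag variety of $G_0$ defined by $\fp_\eta$, and let $\mathcal E$ be the homogeneous bundle on $F$ with fibre $\fg_1/(\fg_1\cap\fp_\eta)$. It is generated by $\fg_1$. Freeness says that a generic such section has a nonempty zero locus $Z$, necessarily of dimension $k=\dim F-\mathrm{rank}\,\mathcal E$.

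Choose $f$ to agree to high order with $(\|\cdot\|^2-\|\la+\eta\|^2)^k$ along $W(\la+\eta)$, and to vanish to high order along the other orbits $W(\la+\eta')$. Evaluate \eqref{eq-trace} at $\la+\epsilon$ and let $\epsilon\to0$. Only $W_0\eta$ contributes. Up to sign, the vanishing denominators are the tangent weights of $F$, and the vanishing numerators are the weights of $\mathcal E$. By the localization formula, the limit is a nonzero multiple of $\int_Fc_{\rm top}(\mathcal E)h^k$, where $h$ is the ample class defined by $\eta$. This is the degree of $Z$, so it is nonzero.

Thus the summand $\mathcal H_\eta\subseteq\mathcal H$ for $\la+\eta$ contains a vector with nonzero $v_0$-coefficient. Lemma \ref{lem-cas} gives the weak inequality. If equality held, $C'=C+\ip e{e^*}$ would be nilpotent on $\mathcal H_\eta$. The compression of $C'+C'^*\ge0$ to $\mathcal H_\eta$ would then have trace zero. So $\mathcal H_\eta$ would lie in $\ker(C'+C'^*)$, which is orthogonal to $v_0$, a contradiction.
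\end{proof}

\subsection{Nonspherical modules}
Now $\mu$ is arbitrary. Lemma \ref{lem-transfer}, applied to $\delta=\mu+\al$ for roots $\al$ of $M$, and Proposition \ref{prop-free} give the following version of the adjoint $K$-type test of \cite[\S12]{V86}.

\begin{corollary}\label{cor-A}
Let $J$ be unitary. Let $M\subseteq L$ be a Levi subgroup containing all active roots with $p_\al q_\al=1$, with $J_M$ Hermitian. On each factor of $M$ of type $A$, every string of $\la$ has lower end $<\hf$ and upper end $>-\hf$. If $\la$ is integral on that factor, all its strings are centred, and that factor of $J_M$ is unitary.
\end{corollary}

Suppose the derived group of $L$ has type $D_4$, $D_5$ or $E_6$; we allow $L=G$. Let $E_0$ be a minuscule representation of it. Call $E_0$ {\bf obstructed} if some active root $\al$ with $p_\al q_\al=2$ restricts to a weight of $E_0$. Such a root has $|\ip\mu\al|=1$ and $|\ip\la\al|=\frac32$.

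\begin{proposition}\label{prop-test}
Let $J$ be unitary and let $\eta$ be a weight of $E_0$ that is free for $J_L$. Then either $\ip\la\eta>-1$, or $E_0$ is obstructed and $\ip\la\eta\in\{-1,-\frac32\}$.
\end{proposition}
\begin{proof}
Take $\mu$ dominant. Active roots outside $L$ have $p_\al q_\al\ge2$. The roots with $\ip\mu\al=1$ form orbits $U_j=W_L\al_j$, where $\al_j$ is simple. Put $V^j=V_{\mu+\al}$ for $\al\in U_j$. These $K$-types are distinct, because $\mu+\al$ is dominant for the $L$-dominant $\al\in U_j$. If $\al\in U_j$ is active with $p_\al q_\al=2$, then $V^j$ is the lowest $K$-type of $X_\al$.

The representation $E_0\otimes E_0^*$ consists of the trivial representation, the adjoint one, and one with highest weight $\gamma$ of squared length $4$. Suppose $V_{\mu+\gamma}=V^j$. Then $\mu+\gamma$ is not dominant, so $\ip\gamma{\al_i}=-2$ and $\ip\mu{\al_i}=1$ for some $i$. Since $s_i(\mu+\gamma)=\mu+(\gamma+\al_i)$ and $\gamma+\al_i\in U_i$, we have $i=j$. By inspection, $\ip\gamma{\al_j}=-2$ forces $U_j$ to restrict to the weights of $E_0$ or $E_0^*$. So if $E_0$ is not obstructed, Lemma \ref{lem-transfer} shows that $J_L$ is positive on all three types, and Proposition \ref{prop-free} gives $\ip\la\eta>-1$.

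Now let $E_0$ be obstructed by a root in $\pm U_j$. The weight $-w\eta$ of $E_0^*$ is free and has the same pairing with $\la$. So we may assume that $U_j$ restricts to the weights of $E_0$. Let $M$ be generated by $L$ and $\al_j$. Its derived group has type $D_5$, $D_6$, $E_6$ or $E_7$, and $\mu$ restricts to a minuscule weight $\omega$ of it. We work in this derived group. Let $E$ have lowest weight $-\omega$, and identify $\eta$ with a weight $\al-\omega$ of $E$, where $\al\in U_j$. Then
\begin{equation}\label{eq-drop}
\|\la_L+\eta\|^2-\|\la_L\|^2=2\ip\la\eta+1 .
\end{equation}
Let $\delta$ be the highest root of $M$. The longest highest weight in $V_\delta\otimes E^*$ is $\omega+\delta$, which corresponds to $V^j$. As the $V^i$ are distinct, Lemma \ref{lem-transfer} shows that $J_M$ satisfies the positivity hypothesis of Lemma \ref{lem-cas}.

Assume $\ip\la\eta<-1$. Since $\ip\delta\omega=1$, Lemma \ref{lem-cas} shows that $V_\delta$ does not occur in the $(\la_L+\eta)$-summand of $E\otimes J_M$. By Proposition \ref{prop-free}, it does occur in that summand of $E\otimes\Ind_L^M(J_L)$, which has $\Ind_L^M(E_0\otimes J_L)$ as a subquotient. By Lemma \ref{lem-transfer}, it therefore occurs in $X(\la_L+\eta';s_{\al'}\la_R)$, for some active $\al'\in U_j$ and some weight $\eta'$ of $E$ with $\|\la_L+\eta'\|=\|\la_L+\eta\|$. Comparing with the lowest $K$-type gives
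$$\|\omega+\eta'\|^2+2q_{\al'}(p_{\al'}+\ip{\eta'}{\al'})\le2 .$$
The second term is nonnegative. Also $\eta'\ne-\omega$, because $\|\la_R\|=\|\la_L\|$. Hence $\omega+\eta'\in U_j$ and $p_{\al'}=-\ip{\eta'}{\al'}=\pm1$. As $q_{\al'}=p_{\al'}-1\neq0$, we get $p_{\al'}=-1$ and $\omega+\eta'=\al'$. So $\ip\la{\eta'}=-\frac32$, and \eqref{eq-drop} gives $\ip\la\eta=-\frac32$.
\end{proof}

Let $L$ have type $D_4$ or $D_5$, write $\la=(x_i)$, and let $n(x)$ be the multiplicity of $x$ among the $\pm x_i$. For unitary $J$, the proposition gives the {\bf vector test}:
\begin{equation}\label{eq-V}
\text{if $x\ge1$ and $n(x)>n(x-1)$, then the vector representation is obstructed and $x\in\{1,\tfrac32\}$.}
\end{equation}
For $D_4$ it applies in each of the three coordinate systems given by triality.

\subsection{Two sign computations}
\begin{lemma}\label{lem-sign}
The spherical module with $\la=(t+\hf,t-\hf,x,\la_0)$ has an indefinite form
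\begin{itemize}
\item[(a)] on $V_{(2,0,0,0)}$ in type $D_4$, if $\la_0=(0)$, $1<t<\frac32$ and $x=3-2t$;
\item[(b)] on the adjoint $K$-type in type $D_5$, if $\la_0=(1,0)$, $t=\frac54$ and $x=\frac32$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $I(t,x)$ be induced from a character of the Levi subgroup $M$ of type $A_1$, respectively $A_1+D_2$. It is irreducible at the given points. Indeed $R$ is the root system of $M$, except at $t=\frac76$ in (a), where Lemma \ref{lem-split}(i) applies. For $t=0$ and small $x>0$, it is irreducible and unitarily induced from $GL(2)\times D_2$, respectively $GL(2)\times D_3$. Join such a point to the given one by a segment.

The operator defining the form is a product of operators for the Levi subgroups $M'$ containing $M$ in corank one. On our $K$-type, only the trivial and adjoint types of $K\cap M'$ contribute. The adjoint type has multiplicity one in the degenerate series of the relevant simple factor of $M'$, and lies in the spherical subquotient unless that subquotient is trivial. So a factor can be singular only where $|t\pm x|=\frac32$; or where $t=\frac32$ or $x=1$ in (a); or where $t=\frac52$ or $x=2$ in (b).

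The segment meets only the line $t+x=\frac32$. The corresponding $GL(3)$ operator acts on a one-dimensional space by a multiple of $(\frac32-t-x)/(\frac32+t+x)$; see \cite[\S5.2]{WZ}. So one eigenvalue changes sign.
\end{proof}

\section{Proof of non-unitarity}\label{sec-nonunit}
Let $J$ be a basic module of $E_6$. We show that it appears in Theorem \ref{thm-e6}.

\subsection{Case I, spherical}\label{sec-Isph}
Here $\la=(u;u;z)$. If two consecutive values $u_c>u_b$ differ by at least $2$, then $(e_b;-e_c;0)$ is a free weight with value at most $-2$, contradicting Proposition \ref{prop-test}. As $J$ does not split, it follows that $u=\rho_3$. We may permute the $z_i$ and replace $z$ by $-z$.

If some $z_i-z_j$ equals $1$, write $z=(s+\hf,s-\hf,-2s)$ with $s\ge0$. For $s>\frac56$, the root $\eta=(0;0;e_3-e_2)$ contradicts Corollary \ref{cor-root}. So $J$ is in (c).

Otherwise define $0\le l\le k$ as in (d). Corollary \ref{cor-root} with $\eta=(0;0;e_3-e_1)$ gives $k+l\le2$. No $z_i$ is an integer, so $k\ne l$ and $2k+l\neq3$. Two regions outside (d) remain.

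The first is $l<k<1<k+l$. There the module $I$ induced from $2A_2$ is irreducible. This region is separated from the unitary region $k+l<1$ by one wall. On that wall an $SL(2)$ operator changes one sign on the adjoint $K$-type, so $J$ is not unitary.

The second is $2k+l>3$, $k+l\le2$. There every active root outside $2A_2$ has $p_\al q_\al=4$. Since $\|\gamma_3\|^2=6$, Lemma \ref{lem-transfer} shows that $V_{\gamma_3}$ has constant multiplicity, and hence constant signature, on this convex region. For $l=0$ and $\frac32<k<2$, $J$ is irreducibly induced from Stein's series of $A_5$ with $2t=2k/3\in(1,2)$. By \eqref{eq-stein}, the form is not positive on $V_{\gamma_3}$.

\subsection{Case I, $\mu\neq0$ and $z'=z$}
The group $L$ has type $D_4$ if the $\mu_a$ are distinct, and type $D_5$ otherwise. The roots of $D_4$ are those of the third factor and the $\pm(e_a;e_a;e_i)$. For $\{a,b,c\}=\{1,2,3\}$, there are standard coordinates on $D_4$ in which $\la$ is
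$$x_i=z_i-\hf\nu_a\quad(i\le3),\qquad x_4=\hf(\nu_b-\nu_c).$$
If $\mu_b=\mu_c$, appending $0$ gives standard coordinates on $D_5$. Since $R\subseteq3A_2$, the numbers $x_i\pm x_4$ and $x_i+x_j$, for distinct $i,j\le3$, are not integers. The vector representation can be obstructed only if $|\mu_b-\mu_c|=1$.

\emph{Type $D_4$.} If the pair $(b,c)$ is active, then $|x_4|\ge\frac32$ by \eqref{eq-above}. So \eqref{eq-V} gives $|\nu_b-\nu_c|=3$, and hence $|\mu_b-\mu_c|=1$. As $J$ does not split, at least two pairs are active, say $(a,b)$ and $(a,c)$. Then $|\mu_b-\mu_c|=2$, so $(b,c)$ is not active, and $\nu_b=\nu_c$. Up to sign we have $x_4=0$ and $x_1+x_2+x_3=3$.

By the unobstructed test, each string in $(x_1,x_2,x_3)$ has lower end $<1$. So the three entries are not all singletons. They do not form one string either, since they are not integers. Hence $\la=(t+\hf,t-\hf,3-2t,0)$ with $1<t<\frac32$. The proof of Proposition \ref{prop-test} shows that $J_L$ is positive on $(2,0,0,0)$. This contradicts Lemma \ref{lem-sign}(a).

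\emph{Type $D_5$.} Let $\mu_b=\mu_c$. Then $x_4\in\Z$, and \eqref{eq-V} gives $|x_4|\le1$. If $x_4=0$, then $P_b=P_c$ and $J$ splits by Lemma \ref{lem-split}(ii). So $\{P_b,P_c\}$ is a string. By Lemma \ref{lem-split}(i), $P_a$ lies beyond one of its ends, differing from that end by $\pm(g,g')$ with distinct positive integers $g,g'$. Up to sign, $x_4=1$ and $x_1+x_2+x_3=g+g'+1$.

The spinor weight $\hf(-1,-1,-1,1,1)$ is free and has value $-\hf(g+g')$. So $\{g,g'\}=\{1,2\}$, and $\mu$ is minuscule. The strings in $(x_1,x_2,x_3)$ have lower ends $<1$ and total sum $4$. This forces $(\frac73,\frac43,\frac13)$, so $J$ is in (f).

\subsection{Case I, $z'\neq z$}
Let $z'=s_\al z$ with $\al=(0;0;e_1-e_2)$. The centralizer of $\al$ has type $A_5$ and contains $w$. In its standard coordinates, $\la$ has entries $\pm y_a$ with $y_a=\hf(\nu_a+z_3)$, and both corresponding entries of $\mu$ equal $\mu_a$. Its intersection $M$ with $L$ contains all active roots with $p q=1$. If $\mu_a=\mu_b$, then $y_a+y_b\notin\Z$.

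By Corollary \ref{cor-A}, within each level set of the $\mu_a$, the strings of the $y_a$ have lower end $<\hf$ and upper end $>-\hf$. If the longest has length at most two, the others are singletons in $(-\hf,\hf)$, and $J$ splits by \eqref{eq-above} and Lemma \ref{lem-split}(i). Hence $u=u'=\rho_3$ and $\mu=\pm m\al$ with $m\ge1$. So $L$ has type $A_5$, and $J_L$ is in Stein's series with $t=\hf|z_3|<\frac32$ and $2t\notin\Z$.

Since $J$ is basic, there are active roots outside $L$. They lie in the third factor and have $\{|p|,|q|\}=\{n,n+m\}$, where $n\ge1$ and $t=(2n+m)/6$. As $2t\notin\Z$, we have $(n,m)\ne(1,1)$ and $t>\hf$. By \eqref{eq-stein}, $J_L$ is negative on $\gamma_2$ or $\gamma_3$. Lemma \ref{lem-transfer} then requires $2n(n+m)\le6$. So $(n,m)=(1,2)$, which is (e).

\subsection{Case II}\label{sec-II}
\begin{lemma}\label{lem-even}
Every row has even size, and no row consists only of zeros.
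\end{lemma}
\begin{proof}
Otherwise, divide the indices into blocks, namely the rows, with each zero row divided into singletons. Some block has odd size. A root $e_i+e_j+e_k\pm\beta/2$ is in the span of $\beta$ and the roots within blocks only if $\{i,j,k\}$ contains half of each block. So $\pm\beta$ and the roots within blocks form a proper Levi subgroup $M$. Corollary \ref{cor-A} applies to $M$. It shows that all strings are centred and $s\le\hf$. Hence $J_M$ is unitary, a contradiction.
\end{proof}

\emph{Suppose $\mu=0$.} We claim that all strings of $(\la_1,\dots,\la_6)$ are centred. If not, some string has upper end $\la_i\le-1$. For $s\ne\hf$, the weight $e_i-\beta/2$ is free with value $\la_i-s$, contradicting Proposition \ref{prop-test}.

For $s=\hf$ the entries are integers, since $R\neq E_6$. We find a free weight $e_i+e_j$ with value at most $-2$. If the string has a second entry, or another string has upper end $\le-1$, take that for $\la_j$. Otherwise the entries other than $\pm\la_i$ form centred strings of odd lengths with sum $4$. One of these is $(0)$. Then $\la_i\le-2$, since $(0)$ and $(-1)$ cannot both be strings, and we take $\la_j=0$. This proves the claim.

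As $J$ does not split, $\la=(\rho_6;s\beta)$. Corollary \ref{cor-root} with $\eta=-\beta$ gives $s\le1$, which is (b).

\emph{Suppose $\mu\ne0$.} Pair the indices in each row so that the entries of $\la$ are $\pm h_a/2$ with $h_a\geq 0$, for $a=1,2,3$. Let $m_a$ be the corresponding entry of $\mu$, normalized so that $m_a\equiv h_a$ modulo $2$. Choose $b,c$ with $m_b\equiv m_c$ modulo $2$, and with $m_b=m_c$ if possible. Then $L$ has type $D_4$, or $D_5$ if $m_b=m_c$. In standard coordinates
\begin{equation}\label{eq-arcs}
\la=\hf(h_b+h_c,\ h_b-h_c,\ h_a+h_d,\ h_a-h_d),
\end{equation}
where $h_d=2s$, and $0$ is appended for $D_5$. The first two entries are integers and the next two are not. The vector representation is not obstructed, as $m_b-m_c$ is even.

If $h_a\ge3$, then \eqref{eq-V} for the third entry forces $h_d=1$, and then fails for the fourth. So $h_a\le2$. For the integer entries, \eqref{eq-V} and Lemma \ref{lem-even} give $\{h_b,h_c\}=\{1,1\}$, or also $\{2,0\}$ or $\{3,1\}$ in type $D_5$. In each case the longest string in the row of $b$ is centred and satisfies Lemma \ref{lem-split}(i), by \eqref{eq-above}. So $J$ splits, a contradiction.

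\subsection{Case III}
\emph{Suppose $\mu\neq0$.} Then $\la$ is integral for $L$. The factors of $J_L$ of type $A$ are unitary by Corollary \ref{cor-A}. If $L$ has type $D_4$ or $D_5$, we can choose standard coordinates in which $\la$ has integer entries. For $D_4$ this uses triality; for $D_5$ a Hermitian parameter has an entry $0$. The vector representation is then not obstructed, and \eqref{eq-V} gives $n(0)\ge n(1)\ge\cdots$. So $2\la$ is the neutral element of an $\mathfrak{sl}_2$-triple, and $J_L$ is special unipotent up to a unitary twist. It is unitary \cite{B89}, a contradiction.

\emph{Suppose $\mu=0$.} Take $\la$ dominant. Its values on $\al_1,\dots,\al_6$ have the form $(a,b,c,d,c,a)$. The minuscule weights
$$-\omega_1,\qquad\omega_1-\omega_2,\qquad\omega_1-\omega_3,\qquad\omega_3-\omega_4$$
have values
$$-(2a+b+3c+2d),\quad -(b+c+d),\quad -(a+b+3c+2d),\quad -(a+b+2c+2d).$$
If $\ip\la{\al_j}\ge2$ with $j\le4$, no root of $\fg_1$ involves $\al_j$. The $j$-th weight is then free, contradicting Proposition \ref{prop-test}. So $a,b,c,d\in\{0,1\}$.

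If $c=0$ or $a=b=c=1$, then $2\la$ is the weighted Dynkin diagram of an even nilpotent orbit. The orbit is distinguished, since otherwise $J_M$ is special unipotent for a proper $M$. The orbits $E_6$ and $E_6(a_1)$ give (a), and $E_6(a_3)$ gives (b) with $s=\hf$. Six diagrams remain, all with $c=1$.

If $b=0$, we show that $\eta=\omega_1-\omega_2$ is free, which is a contradiction as its value is at most $-1$. For $d=1$, the only root of $\fg_1$ outside $\fp_\eta$ is $\al_2+\al_4$. The $SL(2)$ of $\al_2$ removes that component. For $d=0$, the $SL(3)$ of $\al_2,\al_4$ lies in $G_0$. The components of $\fg_1$ generated by $\al_3$ and $\al_5$ are two copies of $\mathbb C^3$ if $a=1$, and of $\mathrm{Hom}(\mathbb C^2,\mathbb C^3)$ if $a=0$. Freeness asks for a plane in $\mathbb C^3$ containing both vectors, respectively containing the image of the second map and the image of some line under the first. Such a plane exists.

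If $(a,b,d)=(0,1,1)$, then $-\omega_1$ is free, because the $SL(2)$ of $\al_1$ removes the component $\al_1+\al_3$. This is again a contradiction.

If $(a,b,d)=(0,1,0)$, then $\la$ is conjugate to $(\rho_6;\frac32\beta)$. By Lemma \ref{lem-birat}, unitarity would extend to all $s$ near $\frac32$, contradicting Corollary \ref{cor-root}. This completes the proof of Theorem \ref{thm-e6}. \qed

\section{Genuine unitary dual of $E_7$}\label{sec-e7}
\subsection{Main theorem}
For $\mu=\omega_7$ the group $L$ has type $E_6$, and we write $\la$ in the coordinates of Section \ref{sec-coord}.

\begin{theorem}\label{thm-e7}
Let $G$ be of type $E_7$. The following modules are unitary, and every genuine basic module is one of them.
\begin{itemize}
\item[(a)] $\mu=\omega_7$, and $\la=(\rho_6;4\beta)$.
\item[(b)] $\mu=\omega_7$, and $\la=(\rho_3;\rho_3;(s-\frac54,-s-\frac54,\frac52))$ with $0<s<\frac14$.
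\end{itemize}
\end{theorem}

Let $J$ be genuine and basic. By Proposition \ref{prop-fold}, $R$ is $A_7$, $2A_3$ or $2A_3+A_1$.

\subsection{The case $R=A_7$}
Use coordinates in $\mathbb R^8$ modulo constants. The other roots are the sums of four distinct $e_i$. The weight $\la_L$ has integer entries with odd sum, and $w\in S_8$. Rows and splitting are defined as in Case II, and Lemma \ref{lem-even} holds with the same proof.

We thus get four pairs with data $(h_a,m_a)$, where $h_a\equiv m_a$ modulo $2$ and $\sum m_a$ is odd. So exactly three of the $m_a$ have the same parity. The group $L$ has type $D_4$, $D_5$ or $E_6$ according as none, two or three of the $m_a$ coincide. In the first two cases $\la$ is given by \eqref{eq-arcs}, where we take $m_b\equiv m_c$ modulo $2$, and $m_b=m_c$ for $D_5$. The first two entries are integers, the next two are half-integers, and $h_a,h_d\ge1$. Hence \eqref{eq-V} gives
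$$\{h_a,h_d\}=\{1,2\},\qquad\text{or}\qquad\{h_a,h_d\}=\{1,4\}\ \text{ and }\ |m_a-m_d|=1 .$$

\emph{Type $D_4$.} Let $a$ be the index of exceptional parity. If $h_b,h_c$ were even, the first entry would violate \eqref{eq-V}. So the three other $h$'s equal $1$. Their $m$'s are distinct, so they cannot all be $m_a\pm1$. Hence $h_a=2$, and $J$ splits by Lemma \ref{lem-split}(i).

\emph{Type $D_5$.} By \eqref{eq-V}, $\{h_b,h_c\}$ is $\{3,1\}$, $\{2,0\}$ or $\{1,1\}$. All entries in other rows are at most $2$. In the first two cases $J$ splits by \eqref{eq-above} and Lemma \ref{lem-split}(i). In the third, the row consists of two equal strings, with at most one point above and one below them. So $J$ splits by Lemma \ref{lem-split}(ii).

\emph{Type $E_6$.} Here $\la=(\la_1,\dots,\la_6;s\beta)$, where $\pm s$ are the entries of the short row and $2s$ is a positive integer. The long row consists of centred strings by the argument of Section \ref{sec-II}, as every free weight used there now has value at most $-2$.

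By Lemma \ref{lem-split}(i), the point with entry $s$ is above the top of the longest string. By Lemma \ref{lem-split}(ii), applied to the second longest, there is only one string. Let $(g,g')$ be the difference between that point and the top of the string, so $g\ne g'$. The free weight $e_1-\beta/2$ has value $-\hf(g+g')$. Hence $\{g,g'\}=\{1,2\}$, which is (a).

In (a) the corresponding module of $SL(8)$ is finite-dimensional, and $\la_L$ and $\la_R$ are conjugate to $(8,6,5,4,3,2,1,0)$, that is, to $\rho/2$. So both annihilators are the unipotent ideal of the rigid orbit $4A_1$ \cite[Table D.1]{LMM}, and the module is unitary by \cite{DM}.

\subsection{The cases $R=2A_3$ and $2A_3+A_1$}
Let $\beta$ be a root orthogonal to $2A_3$. The roots outside $2A_3+A_1$ are $\pm(e_a;e_b;\pm\beta/2)$ and $(e_a+e_b;e_c+e_d;0)$ with $a\neq b$, $c\neq d$. As in Case II, $w\beta=-\beta$. So
$$\la_L=(u;u';s\beta),\qquad\la_R=(u';u;s\beta),\qquad s\ge0 .$$
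Define $P_a$, $\mu_a$, $\nu_a$ and splitting as in Case I. As the roots of the second kind are not integral, exactly three of the $\mu_a$ are congruent modulo $2$. Again $L$ has type $D_4$, $D_5$ or $E_6$ according as none, two or three coincide.

In the first two cases, take $\mu_b\equiv\mu_c$ modulo $2$, with $\mu_b=\mu_c$ for $D_5$. Then
$$\la=\big(\hf(\nu_b-\nu_c),\ \hf(\nu_a-\nu_d),\ y+s,\ y-s\big),\qquad y=\tfrac14(\nu_b+\nu_c-\nu_a-\nu_d),$$
with $0$ appended for $D_5$. The first entry is an integer, the second is a half-integer, $4y$ is odd, and $y\pm s\notin\hf\Z$. So \eqref{eq-V} gives
\begin{equation}\label{eq-bounds}
|\nu_b-\nu_c|\le2,\qquad|\nu_a-\nu_d|\in\{1,3\},\qquad|y|\le\tfrac54,\ \text{ with equality only if }s=\hf .
\end{equation}

\emph{Type $D_4$.} By \eqref{eq-above} and \eqref{eq-bounds}, an active pair joins the index of exceptional parity to one whose $\mu$-entry differs by $1$. There are at most two such pairs. So some point is comparable with no other, and $J$ splits.

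\emph{Type $D_5$.} If $P_b=P_c$, the bound on $y$ allows at most one point above and one below them. So $J$ splits by Lemma \ref{lem-split}(ii). Otherwise $\{P_b,P_c\}$ is a string. By Lemma \ref{lem-split}(i) and the symmetry $\nu\mapsto-\nu$, we may assume that $P_a$ is above its top. Measured from $\hf(\nu_b+\nu_c)$, we then have $\nu_a\ge4$ and $\nu_d\ge1$. By \eqref{eq-bounds} both are equalities and $s=\hf$. So $\la$ is conjugate to $(\frac74,\frac34,\frac32,1,0)$, and Lemmas \ref{lem-sign}(b) and \ref{lem-transfer} give a contradiction.

\emph{Type $E_6$.} Let $\mu_1=\mu_2=\mu_3$. Translate the points so that $P_a=(v_a,v_a)$ for $a\le3$, with $\sum v_a=0$. Let $r$ be the mean of the coordinates of $P_4$; we may assume $r\geq0$. In the coordinates of Case I,
$$\la=(v;v;(s-\tfrac r2,-s-\tfrac r2,r)).$$
As in Section \ref{sec-Isph}, consecutive values of $v$ differ by at most $1$. By Lemma \ref{lem-split}(i), $P_4$ is above the top of the longest string. By Lemma \ref{lem-split}(ii), $v=\rho_3$. Write $P_4=(1+g,1+g')$, so $g\ne g'$. The free weight $(0;e_1;-e_3)$ has value $-\hf(g+g')$. Hence $\{g,g'\}=\{1,2\}$, $r=\frac52$, and $\mu$ is conjugate to $\omega_7$.

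Thus $J=J(s)$ has the parameter in (b), for some $s\ge0$ with $s\notin\frac14+\hf\Z$. If $s\ne\hf$, the weight $(-e_3;0;e_2)$ is free with value $-\frac14-s$. So $s<\frac34$.

\subsection{The complementary series}
The following proposition completes the proof of Theorem \ref{thm-e7}.

\begin{proposition}
$J(s)$ is unitary for $0\le s<\frac14$, and is not unitary for $\frac14<s<\frac34$.
\end{proposition}
\begin{proof}
The centralizer $M$ of $\beta$ has type $D_6$. On its derived group, $J_M$ is Brega's unitary representation with infinitesimal character $(\frac52,\frac32,\hf,2,1,0)$; see \cite{Br99} and \cite[\S3.4]{WZ}. The module $I(s)=\Ind_M^G(J_M)$ is unitarily induced at $s=0$. It is irreducible there and for $s\notin\frac14\Z$. This proves the first claim.

Next we compare the two sides of $s=\frac14$. For $s\neq\frac14$ nearby, $J_L$ is irreducibly induced from a character of $2A_2$. Its form is given by a product of six operators, attached to the $z_i$ and the $z_i-z_j$. At $s=\frac14$ we have $z=(-1,-\frac32,\frac52)$. On the $K\cap L$-types $\mu+\gamma$ with $\|\gamma\|^2\le6$, only the operator for $z_1$ is singular. It is Stein's operator for $GL(6)$ at $2t=1$. By \eqref{eq-stein}, exactly one eigenvalue changes sign, and it belongs to the type $\mu+\gamma_3$. Hence $\sig\,\Ind_L^G(J_L)$ jumps by $\pm2$ on $V=V_{\mu+\gamma_3}$, and does not jump on $V'=V_{\mu+\beta}$.

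For these $s$ we have $R=2A_3$. By Section \ref{sec-typeA}, $\Ind_L^G(J_L)$ has four composition factors, from two choices in each factor $A_3$. One is $J(s)$. The two mixed ones are distinct and Hermitian dual to each other. The lowest $K$-type of the last has squared length $\|\mu\|^2+8$, so it contains neither $V$ nor $V'$. By \eqref{eq-sig}, $\sig\,J(s)$ has the same jumps on $V$ and $V'$. So for $\frac14<s<\hf$, the form of $I(s)=J(s)$ is positive on $V'$ but not on $V$.

At $s=\hf$ we have $R=2A_3+A_1$, and $I(\hf)$ has two composition factors. They are $J(\hf)$ and a module $J'$ which is unitarily induced from $M$ and has lowest $K$-type $V'$. By \eqref{eq-sig},
$$\sig\,I(s)=\sig\,J(\hf)\pm\sig\,J'\qquad(\tfrac14<s<\hf).$$
Positivity on $V'$ forces the sign $+$. So $J(\hf)$ is not positive on $V$. Finally, $I(s)$ is irreducible on $(\hf,\frac34)$ and has the non-unitary factor $J(\hf)$ at an endpoint. Hence it is not unitary on that interval.
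\end{proof}

\begin{thebibliography}{ALTV}
\bibitem[ALTV]{ALTV} J. Adams, M. van Leeuwen, P. Trapa, D. Vogan, \emph{Unitary representations of real reductive groups}, Ast\'erisque 417 (2020).
\bibitem[B89]{B89} D. Barbasch, \emph{The unitary dual for complex classical Lie groups}, Invent. Math. 96 (1989).
\bibitem[B10]{B10} D. Barbasch, \emph{The unitary spherical spectrum for split classical groups}, J. Inst. Math. Jussieu 9 (2010).
\bibitem[BV85]{BV85} D. Barbasch, D. Vogan, \emph{Unipotent representations of complex semisimple groups}, Ann. of Math. 121 (1985).
\bibitem[BG]{BG} J. Bernstein, S. Gelfand, \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. 41 (1980).
\bibitem[BB]{BB} W. Borho, J.-L. Brylinski, \emph{Differential operators on homogeneous spaces I}, Invent. Math. 69 (1982).
\bibitem[Br99]{Br99} A. Brega, \emph{On the unitary dual of $Spin(2n,\mathbb C)$}, Trans. Amer. Math. Soc. 351 (1999).
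\bibitem[CW]{CW} K. Y. Chan, K. D. Wong, \emph{On the Lefschetz principle for $GL(n,\mathbb C)$ and $GL(m,\mathbb Q_p)$}, arXiv:2305.15766.
\bibitem[C06]{C06} D. Ciubotaru, \emph{Unitary $\mathcal I$-spherical representations for split $p$-adic $E_6$}, Represent. Theory 10 (2006).
\bibitem[DM]{DM} D. Davis, L. Mason-Brown, \emph{Hodge theory, intertwining functors, and the Orbit Method for real reductive groups}, arXiv:2503.14794.
\bibitem[Do]{Do} C.-P. Dong, \emph{Unitary representations with non-zero Dirac cohomology for complex $E_6$}, arXiv:1707.01380.
\bibitem[DW1]{DW1} C.-P. Dong, K. D. Wong, \emph{Dirac series for complex $E_7$}, arXiv:2110.00694.
\bibitem[DW2]{DW2} C.-P. Dong, K. D. Wong, \emph{Vogan's FPP conjecture for complex Lie groups}, arXiv:2407.16512.
\bibitem[D75]{D75} M. Duflo, \emph{Repr\'esentations irr\'eductibles des groupes semi-simples complexes}, Lecture Notes in Math. 497 (1975).
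\bibitem[D79]{D79} M. Duflo, \emph{Repr\'esentations unitaires irr\'eductibles des groupes simples complexes de rang deux}, Bull. Soc. Math. France 107 (1979).
\bibitem[K75]{K75} B. Kostant, \emph{On the tensor product of a finite and an infinite dimensional representation}, J. Funct. Anal. 20 (1975).
\bibitem[LM]{LM} E. Lapid, A. M\'inguez, \emph{On parabolic induction on inner forms of the general linear group over a non-archimedean local field}, arXiv:1411.6310.
\bibitem[LMM]{LMM} I. Losev, L. Mason-Brown, D. Matvieievskyi, \emph{Unipotent ideals and Harish-Chandra bimodules}, arXiv:2108.03453.
\bibitem[S90]{S90} W. Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990).
\bibitem[TWZ]{TWZ} W.-Y. Tsai, K. D. Wong, H. Zhang, \emph{Unitary Shimura correspondence for complex classical groups}, arXiv:2608.26795.
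\bibitem[V84]{V84} D. Vogan, \emph{Unitarizability of certain series of representations}, Ann. of Math. 120 (1984).
\bibitem[V86]{V86} D. Vogan, \emph{The unitary dual of $GL(n)$ over an archimedean field}, Invent. Math. 83 (1986).
\bibitem[WZ]{WZ} K. D. Wong, H. Zhang, \emph{The genuine unitary dual of complex spin groups}, arXiv:2303.10803.
\end{thebibliography}
\end{document}
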